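\documentclass[11pt,twoside]{amsart}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand\PP{\mathbb P}
\newcommand\FF{\mathbb F}
\newcommand\ZZ{\mathbb Z}
\newcommand\OO{\mathcal O}
\newcommand\II{\mathcal I}
\newcommand\fa{\mathfrak a}
\newcommand\fm{\mathfrak m}
\DeclareMathOperator\coker{coker}

\title[Smooth limits of complete intersections]{Smooth limits of complete intersections\\ in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider smooth specializations of complete intersections over a discrete
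valuation ring of residue characteristic $p$. The prime $p$ is arbitrary, and
the ring is either of equal characteristic or sufficiently ramified.

We first construct a smooth family of surfaces in $\PP^4$ whose generic fibre
is a complete intersection and whose special fibre is not. This gives a
negative answer, for surfaces, to a question of Peskine and Koll\'ar. Mohan
Kumar had answered it for curves in positive characteristic.

We then let the embedding degenerate. In every dimension at least two, we
construct a smooth limit of hypersurfaces that is not arithmetically
Cohen--Macaulay. From dimension three on, these limits are not weighted
complete intersections, unlike the classical examples of Mori. Both problems
are left open in residue characteristic zero.
\end{abstract}

\maketitle

\section{Introduction}

Let $V$ be a discrete valuation ring with uniformizer $t$, fraction field $K$
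and residue field $k$. If $X$ is a smooth projective $V$-scheme, its special
fibre $X_k$ is called a \emph{smooth limit} of its generic fibre $X_K$. We ask
how far a smooth limit of a complete intersection can be from a complete
intersection. The problem has two versions, according to whether or not the
projective embedding of $X_K$ is required to extend to an embedding of $X$.

The embedded version starts in codimension two. A question attributed to
Peskine and Koll\'ar asks whether a smooth curve in $\PP^3$ that is a limit of
complete intersections must be one itself, see~\cite{EH99}. Mohan
Kumar~\cite{Kum91} gave counterexamples in positive characteristic. The next
case is that of surfaces in $\PP^4$. There one needs a sum of two line bundles
on $\PP^4$ that specializes to an indecomposable bundle, and indecomposable
bundles of rank two are scarce beyond $\PP^3$. On $\PP^4$ there are the
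Horrocks--Mumford bundle~\cite{HM73} and, in positive characteristic, the
bundles of~\cite{Kum97,KPR02}. On $\PP^5$ there are the bundles
of~\cite{Tan76,KPR02} in characteristic two. A recent list can be found in the
introduction of~\cite{RR25}. We know of no example of such a family of
surfaces in the literature. In equal characteristic two, however, the bundles
on $\PP^5$ are a natural source of examples, and we claim no priority in that
case.

The other version is already interesting for hypersurfaces.
Mori~\cite{Mor75} showed that hypersurfaces of composite degree have smooth
limits that are weighted complete intersections but not hypersurfaces. He
asked whether, in dimension at least three, every smooth limit of
hypersurfaces of prime degree is a hypersurface. Ottem and
Schreieder~\cite{OS20} treated quintics, and septic threefolds, over the
complex numbers. In dimension at least three, all the smooth limits of
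hypersurfaces that we know from the literature have the following property.

\begin{definition}
A smooth projective variety $Y$ with an ample line bundle $\OO_Y(1)$ is
\emph{arithmetically Cohen--Macaulay} (ACM) if $H^i(Y,\OO_Y(j))=0$ for
$0<i<\dim Y$ and all $j\in\ZZ$.
\end{definition}

As an example, take general forms $f$ and $g$ of degrees $a$ and $ab$, and a
new variable $z$ of weight $a$. The equations
\[ tz=f,\qquad z^b=g \]
define Mori's family. Its generic fibre is the hypersurface $f^b=t^bg$. Its
special fibre is a cover of the hypersurface $f=0$, and is ACM.

We give counterexamples to both expectations, for every residue characteristic
$p>0$. A complete intersection surface in $\PP^4$ can have an embedded smooth
limit that is not a complete intersection (Theorem~\ref{thm:surfaces}). A
hypersurface of any dimension $d\geq2$ can have a smooth limit that is not ACM
(Theorem~\ref{thm:hyp}).

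Both constructions use additive polynomials, and both borrow from earlier
work. Producing a rank two bundle from a multiple structure goes back to
Ferrand~\cite{Fer75}. Frobenius powers are used to make an equation hold on a
thickening in~\cite{CN78} and in~\cite{Kum91,Kum97,KPR02}. The elimination of
weighted variables on the generic fibre is Mori's device.

From now on, $k$ is an infinite field of characteristic $p>0$, and $e$ denotes
the valuation of $p$ in $V$. Thus $e=\infty$ when $V=k[[t]]$. Our theorems only
need a lower bound on $e$, so $K$ may have characteristic zero.

\vspace{1em}
\textbf{Organization.}
Section~\ref{sec:background} collects three standard tools. In
Section~\ref{sec:additive} we write down a family of finite subgroup schemes
of the affine plane. Section~\ref{sec:surfaces} turns this family into a
degeneration of surfaces. Section~\ref{sec:hyp} treats hypersurfaces and is
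independent of the two sections before it. Section~\ref{sec:conclusion} lists
the cases that we do not reach.

\section{Geometric background}\label{sec:background}

The subscripts $K$ and $k$ indicate restriction to the generic and to the
special fibre.

\subsection{Jumping sections}

Nonzero cohomology on a special fibre will always be detected by an extra
section.

\begin{lemma}\label{lem:jump}
Let $F$ be a coherent sheaf on a projective $V$-scheme, flat over $V$. If
$h^0(F_k)>h^0(F_K)$, then $H^1(F_k)\neq0$.
\end{lemma}

\begin{proof}
Suppose that $H^1(F_k)=0$. The sequence $0\to F\xrightarrow{t}F\to F_k\to0$
shows that $t$ acts surjectively on the finitely generated module $H^1(F)$,
which is therefore zero. Hence $H^0(F_k)=H^0(F)/tH^0(F)$. Since $H^0(F)$ is
free of rank $h^0(F_K)$, the two dimensions are equal.
\end{proof}

\subsection{Serre's construction}

The next statement is usually given over a field~\cite{Har78}. We recall the
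proof, which does not change over $V$.

\begin{lemma}\label{lem:serre}
Let $Z\subset\PP^4_V$ be a closed subscheme whose ideal sheaf $\II$ is
generated at each point of $Z$ by a regular sequence of length two. Suppose
that $\Lambda^2(\II/\II^2)\cong\OO_Z(N)$. Then there is an exact sequence
\[0\to\OO\xrightarrow{s}E\to\II(-N)\to0\]
in which $E$ is a vector bundle of rank two and $Z$ is the zero scheme of $s$.
\end{lemma}

\begin{proof}
The local Koszul resolutions of $\II$ give
\[\mathcal Hom(\II(-N),\OO)\cong\OO(N),\qquad
\mathcal Ext^1(\II(-N),\OO)\cong\Lambda^2(\II/\II^2)^\vee(N)\cong\OO_Z.\]
Since $H^2(\PP^4_V,\OO(N))=0$, the section $1$ of $\OO_Z$ comes from a global
extension. Near a point of $Z$ its class generates $\mathcal Ext^1$, so it is
a unit multiple of the class of the Koszul resolution. This proves both
assertions.
\end{proof}

\subsection{General sections}\label{sec:general}

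Let $Y\subset\PP^n_k$ be smooth of dimension $d$. Let $G$ be a vector bundle
of rank $r$ on $Y$, given as a quotient of $\bigoplus_i\OO_Y(b_i)$ with all
$b_i\geq1$. A \emph{general section} of $G$ is the image of a general tuple of
forms of degrees $b_i$. Such tuples exist over $k$, because $k$ is infinite.

At every geometric point $y$ of $Y$, the tuples surject onto $G/\fm_y^2G$. In
other words, the value and the first derivatives of a section at $y$ can be
prescribed freely. Recall also that for $1\leq c\leq d$, the $c\times d$
matrices of rank less than $c$ have codimension $d-c+1$. These two facts give
the following form of Bertini's theorem, see~\cite{Kle69}.

\begin{lemma}\label{lem:bertini}
If $r\leq d$, the zero scheme of a general section of $G$ is smooth of
codimension $r$, or empty.
\end{lemma}

\begin{proof}
The sections that vanish at a given point with a derivative of rank less than
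$r$ have codimension $r+(d-r+1)=d+1$. The point moves in dimension $d$.
\end{proof}

\section{Some additive polynomials}\label{sec:additive}

Consider the polynomial
\[F=z^{p+1}-u_0^pv_1+u_1^pv_0\]
and the ring $A=\FF_p[u_0,u_1,v_0,v_1,z]/(F)$. As $F$ has degree one in $v_1$,
with coprime coefficients, $A$ is a domain. We take two more variables
$y_0,y_1$, put $\ell=u_0y_0+u_1y_1$, and define
\begin{align*}
\phi&=z^p\ell+v_0y_0^p+v_1y_1^p,\\
\psi_0&=u_0^{p^2+p}\ell+zu_0^{p^2}y_1^p-v_0y_1^{p^2},&\chi_0&=y_1^{p^3},\\
\psi_1&=u_1^{p^2+p}\ell-zu_1^{p^2}y_0^p+v_1y_0^{p^2},&\chi_1&=-y_0^{p^3}.
\end{align*}
Let $I\subset A[y_0,y_1]$ be the ideal generated by these five polynomials.
They are additive in $(y_0,y_1)$. We show that, away from the origin of
$\operatorname{Spec}A$, they cut out a flat family of subgroup schemes of
order $p^3$, and that two of them suffice locally. Everything follows from two
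identities, in which we write $\nu=p^3+p^2+p$.

\begin{lemma}\label{lem:identities}
There is an element $r\in A$ such that, in $A[y_0,y_1]$,
\begin{align}
u_i^{\nu}\phi&=v_i\psi_i^p+z^pu_i^{p^3}\psi_i+v_i^{p+1}\chi_i\qquad(i=0,1),\label{eq:one}\\
v_0^{p+1}\psi_1-v_1^{p+1}\psi_0&=v_0v_1\phi^p-r\phi.\label{eq:two}
\end{align}
\end{lemma}

\begin{proof}
Put $b=u_1^pv_0$ and $c=u_0^pv_1$, so that $c-b=z^{p+1}$.

On the right-hand side of~\eqref{eq:one}, the terms of degrees $p^2$ and $p^3$
in $y$ cancel. For $i=0$ and $i=1$ respectively, what remains is
\[u_0^{p^3+p^2}\bigl(z^pu_0^p\ell+v_0\ell^p+z^{p+1}y_1^p\bigr),\qquad
u_1^{p^3+p^2}\bigl(z^pu_1^p\ell+v_1\ell^p-z^{p+1}y_0^p\bigr).\]
Replacing $z^{p+1}$ by $c-b$ turns the brackets into $u_0^p\phi$ and
$u_1^p\phi$.

For~\eqref{eq:two}, expansion gives
\begin{multline*}
v_0v_1\phi^p-v_0^{p+1}\psi_1+v_1^{p+1}\psi_0\\
=(c^{p+1}-b^{p+1})\ell+(zb^p+z^{p^2}c)v_0y_0^p+(zc^p+z^{p^2}b)v_1y_1^p.
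\end{multline*}
Let $r=zb^p+z^{p^2}c$. Since $z(c-b)^p=z^{p^2}(c-b)$, we also have
$r=zc^p+z^{p^2}b$. Moreover
\[z^pr=(c-b)b^p+(c^p-b^p)c=c^{p+1}-b^{p+1}.\]
The right-hand side of the expansion is therefore $r\phi$.
\end{proof}

We call \emph{charts} the four localizations of $A[y_0,y_1]$ at $u_0$, $u_1$,
$v_0$ and $v_1$.

\begin{proposition}\label{prop:charts}
On the chart of $u_i$, the ideal $I$ is generated by $\chi_i$ and $\psi_i$. On
the chart of $v_i$, it is generated by $\phi$ and $\psi_i$. The corresponding
generators
\[u_i^{-\nu}\,\chi_i\wedge\psi_i,\qquad v_i^{-p-1}\,\phi\wedge\psi_i\qquad(i=0,1)\]
of $\Lambda^2(I/I^2)$ agree on the intersection of any two charts.
\end{proposition}

\begin{proof}
We first check that each pair is a regular sequence on its chart, and that the
quotient is free of rank $p^3$ over the localization of $A$. If $u_i$ is
inverted, $\psi_i$ is a unit times $y_i$ plus a polynomial in $y_{1-i}$, and
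$\chi_i=\pm y_{1-i}^{p^3}$, so this is clear. If $v_i$ is inverted, the parts
of highest degree in $y$ of $\phi$ and $\psi_i$ are $v_0y_0^p+v_1y_1^p$ and
$\pm v_iy_{1-i}^{p^2}$. They form a regular sequence whose quotient is free of
rank $p^3$, so $\phi$ and $\psi_i$ do too.

Let $L$ be the fraction field of $A$. In $L[y_0,y_1]$, identity~\eqref{eq:one}
gives $(\chi_i,\psi_i)=(\phi,\psi_i)$, and identity~\eqref{eq:two} gives
$(\phi,\psi_0)=(\phi,\psi_1)$. So over $L$, each of the four pairs generates
$I$. On its chart, the quotient by a pair has no $A$-torsion. Hence the pair
generates $I$ on that chart.

It follows that $\Lambda^2(I/I^2)$ has no $A$-torsion on the charts or on
their intersections. So the four generators may be compared over $L$. Taking
the exterior product of~\eqref{eq:one} with $\psi_i$, and of~\eqref{eq:two}
with $\phi$, we get
\[u_i^{\nu}\,\phi\wedge\psi_i=v_i^{p+1}\,\chi_i\wedge\psi_i,\qquad
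v_0^{p+1}\,\phi\wedge\psi_1=v_1^{p+1}\,\phi\wedge\psi_0,\]
as required.
\end{proof}

We denote this common generator by $\omega$. For positive integers $\alpha$
and $\beta$, give the variables the following degrees:
\begin{equation}\label{eq:degrees}
\begin{aligned}
\deg u_0&=\alpha,&\deg v_0&=(p^2+p+1)\alpha+\beta,\\
\deg u_1&=\alpha+\beta,&\deg v_1&=(p^2+p+1)\alpha+(p+1)\beta,\\
\deg y_0&=\beta,&\deg z&=(p+1)\alpha+\beta,\\
\deg y_1&=0.
\end{aligned}
\end{equation}
Then $F$ and the five generators of $I$ are homogeneous. One finds
$\deg\phi=\deg v_1$, $\deg\psi_0=\deg v_0$ and
$\deg\psi_1=(p^2+p+1)(\alpha+\beta)$, as well as
\begin{equation}\label{eq:omega}
\deg F=(p+1)^2\alpha+(p+1)\beta,\qquad\deg\omega=\beta-(p^3-1)\alpha.
\end{equation}

\section{Limits of surfaces}\label{sec:surfaces}

The aim of this section is the following theorem.

\begin{theorem}\label{thm:surfaces}
Suppose that $e\geq2p^3$. There are positive integers $N$ and $D$, depending
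only on $p$, with the following property. For every large enough $m$, there is
a closed subscheme $X\subset\PP^4_V$, smooth of relative dimension two over
$V$, such that:
\begin{itemize}
\item[$(i)$] $X_K$ is a complete intersection of degrees $m$ and $m+N$;
\item[$(ii)$] $X_k$ lies on a hypersurface of degree $m-D$, and
$H^1(\II_{X_k}(m-D))\neq0$.
\end{itemize}
In particular $X_k$ is not projectively normal, so it is not a complete
intersection.
\end{theorem}

We would like to substitute forms on $\PP^4$ for $u_0,u_1,v_0,v_1,z$ in the
ideal $I$. They cannot satisfy the equation $F=0$ without having a common
zero. But generators and conormal module of an ideal can be read modulo its
square, so the equation only needs to hold to that order. We achieve this by
making $F$ a high power of $y_0$. The remaining variable $y_1$ becomes the
parameter $t$.

\subsection{A multiple structure}

We set
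\[q=p^4,\qquad\alpha=q-p-1,\qquad\beta=(p+1)^2.\]
By~\eqref{eq:omega}, $\deg F=q\beta$. We define
\[D=q\beta,\qquad N=q\bigl((p^3-1)\alpha-\beta\bigr).\]
Both are positive, since $\alpha>\beta$.

Let $S=V[x_0,\dots,x_4]$, with its usual grading. Let
$\bar u_0,\bar u_1,\bar v_0,\bar v_1,\bar z$ be the powers of
$x_0,x_1,x_2,x_3,x_4$ whose exponents are the degrees~\eqref{eq:degrees} of
$u_0,u_1,v_0,v_1,z$. Then
\[f=F(\bar u_0,\bar u_1,\bar v_0,\bar v_1,\bar z)\]
is a form of degree $D$, and it is nonzero modulo $t$. We read the formulas of
Section~\ref{sec:additive} as polynomials with integer coefficients, and we
substitute
\begin{equation}\label{eq:subst}
u_i\mapsto\bar u_i^{\,q},\quad v_i\mapsto\bar v_i^{\,q},\quad z\mapsto\bar z^{\,q},
\quad y_0\mapsto f,\quad y_1\mapsto t.
\end{equation}
This multiplies all degrees by $q$. Let $\fa\subset S$ be the homogeneous
ideal generated by the images of $\phi,\psi_0,\psi_1,\chi_0,\chi_1$. Let
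$Z\subset\PP^4_V$ be the subscheme it defines, and $\II$ the ideal sheaf of
$Z$. Putting $J=(f^{p^3},t^{p^3})$, we have
\begin{equation}\label{eq:sandwich}
J\subset\fa\subset(f,t).
\end{equation}
So $Z$ is supported on the hypersurface $f=0$ of the special fibre, and has
codimension two in $\PP^4_V$.

\begin{lemma}\label{lem:lci}
At each point of $Z$, the ideal $\II$ is generated by a regular sequence of
length two. Moreover $\Lambda^2(\II/\II^2)\cong\OO_Z(N)$.
\end{lemma}

\begin{proof}
Since $e\geq2p^3$, we have $p\in J^2$. Modulo $p$, the
substitution~\eqref{eq:subst} sends $F$ to $f^q$, and $f^q\in J^2$ because
$q\geq2p^3$. So it induces a ring homomorphism
\[A[y_0,y_1]\to S/J^2,\]
under which $I$ generates $\fa/J^2$.

On $Z$, the coordinates $x_0,\dots,x_3$ have no common zero, since $f=0$ would
then force $x_4=0$. After inverting one of them, the homomorphism extends to
one of the four charts. By Proposition~\ref{prop:charts}, $\fa$ is then
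generated by two homogeneous elements together with $J^2$. As
$J^2\subset\fa^2$, Nakayama's lemma shows that these two elements generate
$\II$ at the points of $Z$ in question. The local rings of $\PP^4_V$ are
regular and $Z$ has codimension two, so they form a regular sequence.

The inclusion $J^2\subset\fa^2$ also gives a map $I/I^2\to\fa/\fa^2$. On each
of the four open sets $x_j\neq0$, $0\leq j\leq3$, the image of $\omega$
generates $\Lambda^2(\fa/\fa^2)$. These images agree on overlaps by
Proposition~\ref{prop:charts}, and they are homogeneous of degree
$q\deg\omega=-N$. Thus they define a nowhere vanishing section of
$\Lambda^2(\II/\II^2)(-N)$.
\end{proof}

\subsection{A degenerating bundle}

\begin{proposition}\label{prop:bundle}
There is a vector bundle $E$ of rank two on $\PP^4_V$ such that
\[E_K\cong\OO\oplus\OO(-N),\qquad H^0(E_k(-D))\neq0,\qquad H^1(E_k(-D))\neq0.\]
\end{proposition}

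\begin{proof}
Let $E$ and $s$ be given by Lemmas~\ref{lem:serre} and~\ref{lem:lci}. As $Z_K$
is empty, $E_K$ is an extension of $\OO(-N)$ by $\OO$. Every such extension on
$\PP^4_K$ splits.

The section $s_k$ is nonzero, because $Z$ does not contain the special fibre.
By~\eqref{eq:sandwich}, its local components are divisible by $f$. So $s_k/f$
is a nonzero section of $E_k(-D)$. On the other hand $E_K(-D)$ has no nonzero
section, since $D$ and $N$ are positive. Lemma~\ref{lem:jump} gives
$H^1(E_k(-D))\neq0$.
\end{proof}

It remains to cut out the surfaces.

\begin{proof}[Proof of Theorem~\ref{thm:surfaces}]
Let $m\geq1$ be such that $E(m+N-1)$ is globally generated. Then $E(m+N)$ is a
quotient of a sum of copies of $\OO(1)$. Take a general section of $E_k(m+N)$,
and lift it to a section of $E(m+N)$ by lifting linear forms. Let $X$ be the
zero scheme of the lift.

The scheme $X$ is locally defined by two equations. By
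Lemma~\ref{lem:bertini} and the Jacobian criterion, it is smooth of relative
dimension two over $V$ at every point of $X_k$. The set where this fails is
closed and misses $X_k$, so it is empty by properness. The fibre $X_K$ is the
zero scheme of a section of $\OO(m+N)\oplus\OO(m)$, which proves~$(i)$.

Since $\det E\cong\OO(-N)$, a twist of the Koszul resolution of $X_k$ reads
\[0\to\OO(-m-N-D)\to E_k(-D)\to\II_{X_k}(m-D)\to0.\]
The line bundle on the left has no cohomology in degrees $0$, $1$ and $2$. So
$(ii)$ follows from Proposition~\ref{prop:bundle}.
\end{proof}

\subsection{An example}

For $p=2$ we have $q=16$, $\alpha=13$ and $\beta=9$. Then
\[f=x_4^{144}-x_0^{26}x_3^{118}+x_1^{44}x_2^{100},\qquad D=144,\qquad N=1312.\]
The second Chern class provides a check on these numbers. Where $x_2\neq0$,
the section $s_k/f$ vanishes on the scheme $u_0^7=z^2u_0+v_0f=0$, in which
$u_0$ stands for $x_0^{208}$. Its zero scheme thus has degree
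$7\cdot208\cdot144$. This equals $144\cdot1456=D(D+N)$, the second Chern class
of $E_K(-D)$.

\section{Limits of hypersurfaces}\label{sec:hyp}

We no longer require the embedding to extend over $V$. This removes the
restriction on the dimension.

\begin{theorem}\label{thm:hyp}
Suppose that $e>p$, and let $d\geq2$. There is a smooth projective $V$-scheme
$X$ of relative dimension $d$, with an ample line bundle $\OO_X(1)$, such
that:
\begin{itemize}
\item[$(i)$] $\OO_X(1)$ embeds $X_K$ in $\PP^{d+1}_K$ as a hypersurface of
degree $2p^{d+1}$;
\item[$(ii)$] $h^0(X_k,\OO(1))\geq d+3$ and $H^1(X_k,\OO(1))\neq0$.
\end{itemize}
In particular $X_k$ is not ACM.
\end{theorem}

Mori's weighted variables are fibre coordinates on a sum of line bundles. We
let this sum degenerate to a bundle $E_k$ that is not a sum of line bundles.
We then need as many equations as the rank to cut out a finite cover in the
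total space of $E_k$, and the Frobenius map supplies them. A linear term is
added to make the cover smooth.

\subsection{The equations}

Let $x_0,\dots,x_{d+1}$ be coordinates on $\PP^{d+1}_V$. Let $o$ be the closed
point $t=x_0=\dots=x_d=0$, and let $U$ be its complement. Choose a quadratic
form $\sigma$ over $V$ whose reduction defines a smooth quadric
$Y\subset\PP^{d+1}_k$ that does not contain $o$. For $0\leq i\leq d$, put
\[a_i=2p^i,\qquad g_i=x_i^{a_i-1}.\]
On $U$ we define two vector bundles of rank $d+1$:
\begin{align*}
E&=\coker\Bigl(\OO(1)\xrightarrow{(g_0,\dots,g_d,\,t)}\bigoplus_{i=0}^d\OO(a_i)\oplus\OO(1)\Bigr),\\
E'&=\coker\Bigl(\OO(p)\xrightarrow{(g_0^p,\dots,g_d^p,\,t^p)}\bigoplus_{i=0}^d\OO(pa_i)\oplus\OO(p)\Bigr).
\end{align*}
We represent their local sections by tuples $(z_0,\dots,z_d,w)$ and
$(z'_0,\dots,z'_d,w')$. The formulas
\[\lambda_i=tz_i-g_iw,\qquad\mu_{ij}=g_jz_i-g_iz_j,\qquad\lambda'_i=t^pz'_i-g_i^pw'\]
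define maps $E\to\OO(a_i)$, $E\to\OO(a_i+a_j-1)$ and $E'\to\OO(pa_i)$. Over
$K$, the $\lambda_i$ identify $E$ with $\bigoplus\OO(a_i)$, and the
$\lambda'_i$ identify $E'$ with $\bigoplus\OO(pa_i)$. We also have
\begin{equation}\label{eq:mu}
t\mu_{ij}=g_j\lambda_i-g_i\lambda_j.
\end{equation}
Where $x_j\neq0$ for some $j\leq d$, we can normalize $z_j=z'_j=0$. The other
entries are then fibre coordinates on $E$ and $E'$. We call them
\emph{standard coordinates}.

\begin{lemma}\label{lem:frob}
There is a polynomial map $\Phi\colon E\to E'$, homogeneous of degree $p$,
such that $\lambda'_i\circ\Phi=\lambda_i^p$ for all $i$. On the special fibre
it raises each standard coordinate to the power $p$. It vanishes only on the
zero section.
\end{lemma}

\begin{proof}
Write $\lambda_i^p=t^pz_i^p-g_i^pw^p+pc_i$, where $c_i$ is a form of degree
$p$ in $tz_i$ and $g_iw$ with integer coefficients. Locally we may take
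\[\Phi(z_0,\dots,z_d,w)=(z_0^p+pt^{-p}c_0,\dots,z_d^p+pt^{-p}c_d,\,w^p).\]
These local maps glue, since the condition $\lambda'_i\circ\Phi=\lambda_i^p$
determines them over $K$. As $e>p$, the element $pt^{-p}$ lies in $tV$, which
gives the description on the special fibre. The last assertion follows from
this description over $k$, and from the defining condition over $K$.
\end{proof}

For $0\leq j<i\leq d$, choose a form $h_{ij}$ over $V$ of degree
$(p-1)a_i-a_j+1$, which is positive. With the convention $\lambda_{d+1}=0$,
put
\[\theta_i=\lambda_{i+1}+\sum_{j<i}h_{ij}\mu_{ij}\quad(0\leq i\leq d),\qquad
\theta_*=x_0^{p-2}\lambda_0.\]
These maps take values in $\OO(pa_i)$ and $\OO(p)$, because $a_{i+1}=pa_i$ and
$a_0=2$. So $(\theta_0,\dots,\theta_d,\theta_*)$ defines a linear map
$\theta\colon E\to E'$. Finally, choose forms $s_0,\dots,s_d,s_*$ over $V$ of
degrees $pa_0,\dots,pa_d,p$. They define a section $s$ of $E'$.

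We let $X$ be the closed subscheme of the total space of $E$ formed by the
points $\xi$ such that
\begin{equation}\label{eq:X}
\Phi(\xi)+\theta(\xi)=s,\qquad t\lambda_0(\xi)=\sigma.
\end{equation}
The line bundle $\OO_X(1)$ is pulled back from $\PP^{d+1}_V$.

\subsection{The generic fibre}

\begin{lemma}\label{lem:generic}
The projection $X\to\PP^{d+1}_V$ is finite. It maps $X_K$ isomorphically onto
a hypersurface of degree $2p^{d+1}$.
\end{lemma}

\begin{proof}
Over $K$ we use the coordinates $\lambda_i$, and we apply the $\lambda'_i$ to
the first equation of~\eqref{eq:X}. It becomes
\[\lambda_i^p+t^p(\theta_i-s_i)-g_i^p(\theta_*-s_*)=0\qquad(0\leq i\leq d).\]
By~\eqref{eq:mu}, the equation of index $i<d$ expresses $\lambda_{i+1}$ as a
polynomial in $\lambda_0,\dots,\lambda_i$ and the $x_j$. Since
$\lambda_0=\sigma/t$, every $\lambda_i$ is eliminated. The equation of index
$d$ becomes a form $H$ of degree $pa_d=2p^{d+1}$, and $X_K$ maps
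isomorphically onto the zero scheme of $H$.

By the last assertion of Lemma~\ref{lem:frob}, the first equation
of~\eqref{eq:X} has no solution at infinity in the projective completion of
$E$. So $X\to U$ is projective and affine, hence finite. Its image $B$ is
closed in $U$, and $B_k\subset Y$ by the second equation. In particular
$B\neq U$, so $H\neq0$.

Scale $H$ so that it has coefficients in $V$ and is nonzero modulo $t$. Its
zero set $W\subset\PP^{d+1}_V$ is then the closure of $B_K$. Hence
$W\cap U\subset B$, and $W_k\subset Y\cup\{o\}$. The hypersurface $W_k$ has no
isolated point, so $o\notin W$. Thus $B$ lies in $W\cup Y$, which is closed in
$\PP^{d+1}_V$ and contained in $U$. This shows that $X$ is finite over
$\PP^{d+1}_V$.
\end{proof}

\subsection{The special fibre}

The scheme $X_k$ is the cover of $Y$ defined by the first equation
of~\eqref{eq:X}. It is ramified where $\theta$ drops rank, so we begin by
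bounding these loci.

\begin{lemma}\label{lem:corank}
Suppose that the reductions of the forms $h_{ij}$ are general. Then for every
$c\geq1$, the locus in $Y$ where $\theta$ has corank at least $c$ has
dimension at most $d-c$. It is empty if $c>d$.
\end{lemma}

\begin{proof}
For $0\leq n\leq d$, let $Y_n\subset Y$ be defined by
$x_0=\dots=x_{n-1}=0$ and $x_n\neq0$. Since $o\notin Y$, these sets cover $Y$,
and the projection $Y\to\PP^d_k$ from $o$ is finite. So $\dim Y_n\leq d-n$.
Put $\delta_i=\sum_{j<i}h_{ij}g_j$.

Let $y$ be a geometric point of $Y_n$. As $g_n(y)\neq0$, the tuples with
$z_0=\dots=z_n=0$ form a subspace of the fibre $E_y$, with coordinates
$w,z_{n+1},\dots,z_d$. On the fibre $E'_y$ we have the well-defined linear
forms
\[\rho_n=\begin{cases}z'_{n-1}&\text{if }n\geq1,\\ w'&\text{if }n=0,\end{cases}
\qquad\qquad\rho_i=z'_i-(g_i/g_n)^pz'_n\quad(n<i\leq d).\]
On our subspace, $\rho_n\circ\theta$ equals $-g_nw$ if $n\geq1$, and
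$-x_0^{p-1}w$ if $n=0$. If in addition $w=0$, then all the $\lambda_i$ vanish,
$\theta_n=0$, and
\[\rho_i\circ\theta=\delta_iz_i-g_i\sum_{n<j<i}h_{ij}z_j\qquad(n<i\leq d).\]
So the matrix of the forms $\rho_n\circ\theta,\dots,\rho_d\circ\theta$ on our
subspace is triangular. Its diagonal consists of a nonzero entry followed by
$\delta_{n+1}(y),\dots,\delta_d(y)$. It follows that the corank of $\theta$ at
$y$ is at most
\[n+\#\{i>n:\delta_i(y)=0\}.\]

For $i>n$, the form $\delta_i$ contains the term $h_{in}g_n$. Hence the
$\delta_i$ with $i>n$ are independent general members of linear systems
without base points on $Y_n$. Any $b$ of them vanish together on a subset of
$Y_n$ of dimension at most $d-n-b$, which is empty if this number is negative.
The lemma follows.
\end{proof}

We fix the forms $h_{ij}$ as in the lemma.

\begin{lemma}\label{lem:smooth}
If the reduction of $s$ is general, then $X_k$ is smooth of dimension $d$.
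\end{lemma}

\begin{proof}
In standard coordinates, $X_k$ is given over $Y$ by
$\xi^{(p)}+\theta\xi=s$, where $\xi^{(p)}$ is the vector of $p$-th powers.
Thus $X_k\to Y$ is finite and locally free. A local basis of its algebra is
formed by the monomials in the coordinates of $\xi$ with all exponents less
than $p$.

The derivative of the equations in the fibre direction is $\theta$. So $X_k$
is smooth at a point $\xi$ above $y$ exactly when the linear map
\[T_yY\to\coker\theta(y)\]
induced by $(\mathrm d\theta)\xi-\mathrm ds$ is surjective. This always holds
if $\theta(y)$ is invertible.

Suppose that $\theta(y)$ has corank $c\geq1$. By Lemma~\ref{lem:corank},
$c\leq d$. The value $s(y)$ leaves finitely many possibilities for $\xi$. For
each of them, surjectivity fails for a set of derivatives $\mathrm ds(y)$ of
codimension $d-c+1$. By Section~\ref{sec:general}, the sections $s$ for which
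$X_k$ is singular above $y$ therefore have codimension at least $d-c+1$. The
points $y$ of corank $c$ form a set of dimension at most $d-c$. So a general
$s$ gives no singular point.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hyp}]
Choose $s$ as in Lemma~\ref{lem:smooth}. By Lemma~\ref{lem:generic}, $X$ is
projective, $\OO_X(1)$ is ample, and $(i)$ holds.

The total space of $E$ is smooth over $V$ of relative dimension $2d+2$, and
$X$ is locally defined in it by $d+2$ equations. By Lemma~\ref{lem:smooth} and
the Jacobian criterion, $X$ is smooth over $V$ of relative dimension $d$ along
$X_k$. By properness, this holds everywhere.

On the special fibre, the last entry $w$ is a well-defined map
$E_k\to\OO(1)$, so it gives a section of $\OO(1)$ on $X_k$. The monomials $1$
and $w$ both belong to the local basis described in the proof of
Lemma~\ref{lem:smooth}. Since no linear form vanishes on $Y$, the sections
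$x_0,\dots,x_{d+1},w$ are linearly independent. Hence
\[h^0(X_k,\OO(1))\geq d+3>d+2=h^0(X_K,\OO(1)),\]
and Lemma~\ref{lem:jump} completes the proof of~$(ii)$.
\end{proof}

A weighted complete intersection in the sense of Mori, of dimension at least
three, is ACM and has Picard group generated by
$\OO(1)$~\cite[\S3]{Mor75}. So $H^1$ vanishes for every line bundle on it, and
we obtain the following consequence.

\begin{corollary}
Suppose that $e>p$. For every $d\geq3$, there is a smooth hypersurface of
dimension $d$ over $K$ with a smooth limit that is not isomorphic to any
weighted complete intersection.
\end{corollary}

\section{Concluding remarks}\label{sec:conclusion}

In residue characteristic $p$, being a complete intersection is not a closed
condition on smooth surfaces in $\PP^4$, and smooth limits of hypersurfaces
need not be ACM in any dimension at least two. Our arguments say nothing when
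$k$ has characteristic zero. They use the additivity of $p$-th powers, and the
degrees grow with $p$. In particular the question of Peskine and Koll\'ar over
$\mathbb C$ is untouched. So is Mori's question on prime degrees, since our
hypersurfaces have degree $2p^{d+1}$.

In mixed characteristic we need ramification, so that additivity holds modulo
a high enough power of $t$. We have not tried to optimize the bounds on $e$,
and we do not know whether either theorem holds for $e=1$.

The dimension in Theorem~\ref{thm:surfaces} comes from the family of
Section~\ref{sec:additive}, whose base is a hypersurface in five variables. We
do not know of a similar family in more variables, which leaves the next case
open.

\begin{question}
In positive characteristic, can a smooth complete intersection threefold in
$\PP^5$ specialize to a smooth threefold in $\PP^5$ that is not a complete
intersection?
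\end{question}

\end{document}
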